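\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ex}{\mathbb E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cA}{\mathcal A}
\newcommand{\cW}{\mathcal W}

\begin{document}

\title{Center foliation: Lyapunov exponents determine the disintegration of volume}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify the disintegration of volume on the center leaves of every volume preserving $C^{1+\alpha}$ partially hyperbolic diffeomorphism $f$ of $\T^3$ homotopic to a linear Anosov $A$. Suppose that $A$ expands its center. The disintegration is atomic if and only if $\lambda^u_f+\lambda^c_f\le\lambda^u_A$. Otherwise the conditional measures have dimension $1-(\lambda^u_A-\lambda^u_f)/\lambda^c_f$, and they are equivalent to Lebesgue measure when this number is $1$. In particular there are open sets of Anosov diffeomorphisms with one atom per center leaf. The results extend to all ergodic measures and to higher dimensional tori. They rest on a formula for the entropy of any ergodic measure of a totally irreducible hyperbolic automorphism along any expanding invariant linear foliation.
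\end{abstract}

\section{Introduction and statements}

This paper is about the conditional measures of volume on the center leaves of partially hyperbolic diffeomorphisms homotopic to a linear Anosov automorphism. We answer two questions:
\begin{itemize}
\item type: for which diffeomorphisms are these measures atomic, singular continuous, or Lebesgue?
\item size: what is their dimension?
\end{itemize}

Near certain skew products and time-one maps of Anosov flows, Avila, Viana and Wilkinson \cite{AVW} proved that only the atomic and the Lebesgue types occur. Var\~ao \cite[Theorem 1.1]{V} found Anosov diffeomorphisms of $\T^3$ of the remaining type. He also showed, for Anosov diffeomorphisms, that a disintegration which is not Lebesgue is singular, and that an atomic one has one atom per leaf.

We call a diffeomorphism $f$ of $\T^d$ \emph{derived from Anosov} (DA) if it is partially hyperbolic with one-dimensional center and homotopic to a hyperbolic automorphism $A$, its linearization. If $d\ge4$ we require in addition that the characteristic polynomial of $A$ be irreducible over $\mathbb Q$, and that $f$ be joined to $A$ by a path of partially hyperbolic diffeomorphisms with one-dimensional center. Replacing $f$ by $f^{-1}$ if necessary, \emph{we always assume that the center exponent $\lambda^c_A$ of $A$ is positive}. We write $\lambda^u_A$ for the sum of the exponents of $A$ along its strong unstable bundle. The corresponding quantities for $f$ and volume are $\lambda^c_f$ and $\lambda^u_f$.

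The following is known on $\T^3$.
\begin{itemize}
\item The disintegration is atomic if $\lambda^c_f<0$ (Ponce, Tahzibi, Var\~ao \cite{PTV}) or $\lambda^c_f=0$ (Tahzibi, Zhang \cite{TZ}).
\item It is not atomic if the entropy of volume exceeds $\lambda^u_A$ (Viana, Yang \cite{VY}). This gives open sets where it is neither atomic nor Lebesgue.
\item For Anosov $f$, it is Lebesgue if and only if all periodic points have the same strong unstable exponent (Gogolev \cite{G}).
\end{itemize}
These results do not decide whether atoms can occur when $\lambda^c_f>0$, and they do not give the dimension in general. Our main theorem covers every case.

\begin{theo}\label{t.main}
Let $f$ be a volume preserving $C^{1+\alpha}$ DA diffeomorphism of $\T^d$. If $d\ge4$, assume that $f^2$ is ergodic. Then exactly one of the following holds.
\begin{itemize}
\item[i)] $\lambda^u_f+\lambda^c_f\le\lambda^u_A$. The disintegration of volume on center leaves is atomic, and a set of full volume meets each leaf in at most one point.
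\item[ii)] $\lambda^u_f<\lambda^u_A<\lambda^u_f+\lambda^c_f$. The conditional measures are singular, have no atoms, and have exact dimension
$$1-\frac{\lambda^u_A-\lambda^u_f}{\lambda^c_f}\in(0,1).$$
\item[iii)] $\lambda^u_f=\lambda^u_A$ and $\lambda^c_f>0$. The conditional measures are equivalent to Lebesgue measure on the leaves.
\end{itemize}
\end{theo}

On $\T^3$ there is thus no hypothesis beyond partial hyperbolicity and the homotopy class. In higher dimension irreducibility cannot be dropped (\S\ref{ss.main}), and the path is used only through Proposition \ref{p.semi}.

The preprint version of \cite{PTV} leaves open whether an Anosov diffeomorphism can have atomic disintegration. Tahzibi and Zhang \cite[Question 1]{TZ} ask whether atoms can occur when $\lambda^c_f$ and $\lambda^c_A$ have the same sign. Both answers are affirmative.

\begin{cor}\label{c.examples}
Let $A$ be a hyperbolic automorphism of $\T^3$ with exponents $\lambda^s_A<0<\lambda^c_A<\lambda^u_A$. Among the volume preserving $C^\infty$ partially hyperbolic Anosov diffeomorphisms homotopic to $A$, those with one atom per center leaf contain a nonempty $C^1$-open set. Moreover, every $s\in[0,1]$ is the dimension of the center conditional measures of some diffeomorphism in this class.
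\end{cor}

Theorem \ref{t.main} follows from a statement about arbitrary ergodic measures.

\begin{theo}\label{t.ergodic}
Let $f$ be a $C^1$ DA diffeomorphism and $\mu$ an ergodic measure with center exponent $\lambda^c(\mu)$.
\begin{itemize}
\item[i)] If $h_\mu(f)\le\lambda^u_A$, a set of full measure meets each center leaf in at most two points, and in at most one if $\mu$ is ergodic for $f^2$.
\item[ii)] If $h_\mu(f)>\lambda^u_A$, then $\lambda^c(\mu)\ge h_\mu(f)-\lambda^u_A$, and the center conditional measures have exact dimension $(h_\mu(f)-\lambda^u_A)/\lambda^c(\mu)$.
\item[iii)] If this dimension is $1$ and $f$ is $C^{1+\alpha}$, they are equivalent to Lebesgue measure on the leaves.
\end{itemize}
\end{theo}

Item i) is the converse of \cite[Theorem A]{VY}. The core of the paper is the following result on linear maps. We say that $A$ is \emph{totally irreducible} if every $A^k$, $k\ge1$, has irreducible characteristic polynomial. We write $h_\nu(A,V)$ for the entropy along the foliation parallel to $V$ (see \S\ref{ss.coding}).

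\begin{theo}\label{t.linear}
Let $A$ be a totally irreducible hyperbolic automorphism of $\T^d$, with expanding subspace $E$. For every nonzero invariant subspace $V\subset E$ and every ergodic measure $\nu$,
$$h_\nu(A,V)=\max\big\{0,\ h_\nu(A)-\log|\det(A|_{E/V})|\big\}.$$
\end{theo}

For the center foliation on $\T^3$, the inequality $\ge$ is \cite[Proposition 2.8]{VY}, where a similar result of J.-S. Xie is credited. The new part is the opposite inequality. It says that projecting $\nu$ along $V$ loses no more entropy than it must.

Statements of this kind come from fractal geometry, and our strategy is Hochman's \cite{H}: a loss of entropy, together with exponential separation, contradicts an inverse theorem for the entropy of sums. Jordan and Rapaport \cite{JR} treat ergodic measures on exponentially separated self-similar subsets of the line. Rapaport \cite{R} and Feng \cite{Fe} treat Bernoulli measures on diagonal self-affine sets. Here the measure is arbitrary, the quotient may be non-conformal and carry rotations, and the coding may have exact overlaps. We therefore prove the inverse theorem that we need, for summands that are only nearly independent. We borrow averaging over scales from \cite{HS}, non-conformal partitions from \cite{R}, and smoothing by independent noise from \cite{BV}.

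\medskip
\textit{Organization of the paper.} Section \ref{s.prelim} fixes definitions and a coding. In \S\ref{s.dis} we deduce Theorems \ref{t.ergodic} and \ref{t.main} and Corollary \ref{c.examples} from Theorem \ref{t.linear}. Section \ref{s.inverse} contains the inverse theorem, and \S\ref{s.linear} the proof of Theorem \ref{t.linear}.

\section{Preliminaries}\label{s.prelim}

\subsection{Partially hyperbolic diffeomorphisms}

We use the pointwise definition, which includes the one in \cite{V}. There are an invariant splitting $E^s\oplus E^c\oplus E^u$ into nontrivial bundles and $N\ge1$ such that
$$\|Df^Nv^s\|<\min\{1,\|Df^Nv^c\|\}\le\max\{1,\|Df^Nv^c\|\}<\|Df^Nv^u\|$$
for unit vectors $v^*\in E^*$ based at the same point.

The next proposition is due to Ures \cite{U} and Hammerlindl and Potrie \cite{HP} for $d=3$ (see also \cite[\S2.2]{TZ}). For $d\ge4$ it is due to Fisher, Potrie and Sambarino \cite[Theorem A and the proof of Corollary C]{FPS}.

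\begin{prop}\label{p.semi}
Let $f$ be DA. Then $A$ is partially hyperbolic with one-dimensional center, $f$ has an invariant center foliation, and there is a continuous surjection $\Phi$ of $\T^d$, homotopic to the identity, with $\Phi\circ f=A\circ\Phi$. The preimage of a center leaf of $A$ is a center leaf of $f$. The preimage of a point is a compact center segment, possibly trivial, of uniformly bounded length.
\end{prop}

Thus $\Phi$ is monotone on center leaves, and $f^2$ preserves the order that they inherit from $E^c_A$. By compactness, center segments of a fixed length larger than that of all fibers have images of length bounded below. Hence preimages of center segments of bounded length have bounded length.

The linearization is totally irreducible. For $d=3$ it is irreducible because $\pm1$ is not an eigenvalue. In any dimension, the characteristic polynomial of $A^k$ is then a power of an irreducible polynomial. It has a simple root, the $k$-th power of the center eigenvalue, so it is irreducible.

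\subsection{Decomposition of measure}

The Rokhlin conditional measures on the plaques of two foliated boxes agree on their overlap up to a constant factor (\cite{AVW}, \cite[Lemma 5.1]{V}). The same holds for measurable partitions subordinate to the foliation, that is, whose element at almost every $x$ is a neighborhood of $x$ in its leaf. So any such partition can be used to decide the type of the disintegration. The conditional measures $\mu_x$ have \emph{exact dimension} $s$ if $\log\mu_x(B(x,r))/\log r\to s$ as $r\to0$ for $\mu$-almost every $x$, the balls being taken in the leaf. In that case they have no atoms if $s>0$, and on curves they are singular if $s<1$.

We write $H$ for Shannon entropy and $I$ for mutual information.

\subsection{Coding the linear map}\label{ss.coding}

Let $A,E,V,\nu$ be as in Theorem \ref{t.linear}, and put $h=h_\nu(A)$. Let $x\mapsto x^+$ be the projection onto $E$ along the contracting subspace. The eigenvalues of $A$ are simple, so there is an inner product on $E$ for which
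$$A|_E=DR=RD,$$
where $R$ is an isometry and $D$ is symmetric with eigenvalues greater than $1$. Let $\cP$ be the set of $D$-invariant subspaces of $E$. For $P\in\cP$, let $\pi_P$ be the orthogonal projection onto $P$, and put $\chi(P)=\log\det(D|_P)$. The function $\chi$ takes finitely many values, and its level sets are compact and $R$-invariant. The subspaces $V$ and $V^\perp$ are invariant under $D$ and $R$, and $\chi(V^\perp)=\log|\det(A|_{E/V})|$.

Choose a fundamental cube $Q=b+[0,1)^d$, with $b\in[0,1]^d$, such that
$$\sum_{k\ge1}\nu\{x:\operatorname{dist}(x,\partial Q)<e^{-\epsilon k}\}<\infty\quad\text{for all }\epsilon>0.$$
By Fubini's theorem almost every $b$ has this property. For $x\in\T^d$ let $x_k\in Q$ represent $A^kx$, and define the \emph{digits}
$$a_k=Ax_{k-1}-x_k\in\Z^d.$$
They take finitely many values. We abbreviate $a_i^j=(a_i,\dots,a_j)$. We have $x_0^+=\sum_{k\ge1}A^{-k}a_k^+$, and the digits $a_k$ with $k\le0$ determine the contracting component of $x_0$ in the same way. So under $\nu$ the digits form an ergodic process of entropy $h$. Denote its law by $\hat\nu$, and put $\cA=\sigma(a_k:k\le0)$.

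Let $\xi$ be the measurable partition generated by $\cA$ and $\pi_{V^\perp}x_0^+$, with conditional measures $\nu_x$. Explicitly,
$$\xi(x)=\{x_0+v:\ v\in V,\ x_k+A^kv\in Q\text{ for all }k\le0\},$$
a bounded convex piece of leaf. The partition $A^{-n}\xi$ is the join of $\xi$ with the partition given by $a_1^n$. By Borel--Cantelli, $\operatorname{dist}(x_k,\partial Q)\ge e^{-o(|k|)}$ almost surely. Hence, for almost every $x$,
\begin{equation}\label{e.inner}
\xi(A^nx)\text{ contains the leaf ball of radius }e^{-o(|n|)}\text{ about }A^nx,\qquad n\in\Z.
\end{equation}
So $\xi$ is increasing and subordinate to the foliation. The entropy along the foliation is $h_\nu(A,V)=H(A^{-1}\xi\mid\xi)$; it does not depend on the choice of such a partition \cite{LY,VY}. The chain rule and Birkhoff's theorem give
\begin{equation}\label{e.smb}
H(a_1^n\mid\xi)=nh_\nu(A,V),\qquad \nu_x\big((A^{-n}\xi)(x)\big)=e^{-nh_\nu(A,V)+o(n)}\quad\text{a.e.}
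\end{equation}

\section{Disintegration}\label{s.dis}

In this section we assume Theorem \ref{t.linear}. The passage from $A$ to $f$ follows \cite{VY,TZ}. Let $f,\mu$ be as in Theorem \ref{t.ergodic}. Put $\nu=\Phi_*\mu$ and $V=E^c_A$.

\begin{lemma}\label{l.fiber}
A set of full $\mu$-measure meets each fiber of $\Phi$ in at most two points, and in at most one if $\mu$ is ergodic for $f^2$. Moreover $h_\nu(A)=h_\mu(f)$.
\end{lemma}

\begin{proof}
The measure $\mu$ is the average of at most two $f^2$-ergodic measures. Take one of them, $\mu'$, with conditional measures $\mu'_x$ on the fibers. The function $x\mapsto\mu'_x\{z:z\le x\}$ is $f^2$-invariant, hence almost everywhere constant. A probability on an interval whose distribution function is almost surely constant is a Dirac mass. So $\Phi$ is injective on a set of full $\mu'$-measure, and it preserves the entropy of $\mu'$. Since entropy is affine, the lemma follows.
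\end{proof}

Theorem \ref{t.linear} now gives
$$h^c:=h_\nu(A,E^c_A)=\max\{0,\,h_\mu(f)-\lambda^u_A\}.$$

\subsection{Proof of item i) of Theorem \ref{t.ergodic}}

Here $h^c=0$. By \eqref{e.smb}, $\nu_y((A^{-n}\xi)(y))=1$ for all $n$, so $\nu_y=\delta_y$ almost everywhere. Consider the invariant set of full measure on which this identity and \eqref{e.inner} hold along the whole orbit. If two of its points lie on one leaf, their backward iterates approach each other exponentially fast. By \eqref{e.inner} they end up in the same element of $\xi$, so the points coincide. Thus a set of full $\mu$-measure meets each center leaf of $f$ in at most one fiber of $\Phi$, and Lemma \ref{l.fiber} concludes. \hfill$\Box$

\subsection{Proof of item ii) of Theorem \ref{t.ergodic}}

Now $h^c>0$. Let $\zeta=\Phi^{-1}\xi$, with conditional measures $\mu_x$, so that $\Phi_*\mu_x=\nu_{\Phi(x)}$. The elements of $\zeta$ are center segments of bounded length, and $\zeta$ is subordinate to the center foliation.

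For $n\in\Z$, let $J_n(x)$ be the preimage of the closed center segment of radius $e^{-n\lambda^c_A}$ about $\Phi(x)$. Then $f(J_n(x))=J_{n-1}(f(x))$. By \eqref{e.inner} and \eqref{e.smb},
\begin{equation}\label{e.mass}
\mu_x(J_n(x))=e^{-nh^c+o(n)}\quad\text{a.e.}
\end{equation}
In particular the measures $\nu_y$ have no atoms. A leaf contains only countably many nontrivial fibers, so the fiber through $\mu$-almost every point is trivial.

Put $\varphi=\log\|Df|_{E^c}\|$ and $\omega_n(x)=\sup_{z\in J_n(x)}|\varphi(z)-\varphi(x)|$. These functions are uniformly bounded and decrease to $0$ almost everywhere. The point $x$ cuts $J_n(x)$ into two halves $J_n^\pm(x)$. For $n=0$ their lengths lie between two positive constants, the lower bound coming from uniform continuity of $\Phi$. By the mean value theorem,
$$\Big|\log|J_n^\pm(x)|+\sum_{j<n}\varphi(f^jx)\Big|\le O(1)+\sum_{j<n}\omega_{n-j}(f^jx).$$
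For each $N$, the last sum is at most $\sum_{j<n}\omega_N(f^jx)+O(N)$, and $\int\omega_N\,d\mu\to0$. Birkhoff's theorem for $f$ and for $f^{-1}$ therefore gives, almost everywhere,
\begin{equation}\label{e.length}
|J_n^\pm(x)|=e^{-n\lambda^c(\mu)+o(n)},\qquad |J_n^\pm(f^{-n}x)|=e^{-n\lambda^c(\mu)+o(n)}.
\end{equation}

Any probability $\mu_x$ on an interval satisfies $\liminf_{r\to0}\mu_x(B(z,r))/r>0$ at $\mu_x$-almost every $z$. So \eqref{e.mass} and \eqref{e.length} imply $\lambda^c(\mu)\ge h^c>0$. The same two estimates then show that the exact dimension is $h^c/\lambda^c(\mu)$. \hfill$\Box$

\subsection{Proof of item iii) of Theorem \ref{t.ergodic}}

We use the argument of Ledrappier and Young \cite[Part I, \S6]{LY}. Since $f$ is $C^{1+\alpha}$, the function $\varphi$ is H\"older. By \eqref{e.length}, for almost every $x$ the function
$$\rho_x(z)=\exp\sum_{n\ge1}\big(\varphi(f^{-n}x)-\varphi(f^{-n}z)\big)$$
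is positive and continuous on the whole center leaf of $x$. Let $L(x)=\int_{\zeta(x)}\rho_x\,dz$, and let $\bar\mu_x$ be the probability $\rho_x\,dz/L(x)$ on $\zeta(x)$. It depends only on $\zeta(x)$. A change of variables gives
$$\bar\mu_x\big((f^{-n}\zeta)(x)\big)=\frac{L(f^nx)}{L(x)}\exp\Big(-\sum_{j<n}\varphi(f^jx)\Big).$$
The left side is at most $1$, so the coboundary $\log L\circ f^n-\log L$ is bounded above. It therefore has integral zero \cite[Proposition 2.2]{LS}. Using \eqref{e.smb},
$$\int\log\frac{\mu_x((f^{-n}\zeta)(x))}{\bar\mu_x((f^{-n}\zeta)(x))}\,d\mu=n(\lambda^c(\mu)-h^c)=0.$$
The left side is the mean relative entropy of $\mu_x$ with respect to $\bar\mu_x$ on the finite partition of $\zeta(x)$ given by $f^{-n}\zeta$. So the two measures agree on this partition for every $n$, and hence $\Phi_*\bar\mu_x=\Phi_*\mu_x$. This common image has no atoms, so neither measure charges the countably many nontrivial fibers. Thus $\mu_x=\bar\mu_x$.

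By invariance, the conditional measures on $f^n\zeta$ are also equivalent to length. By \eqref{e.inner}, the sets $(f^n\zeta)(x)$ exhaust the leaf of $x$. \hfill$\Box$

\subsection{Proof of Theorem \ref{t.main} and Corollary \ref{c.examples}}\label{ss.main}

On $\T^3$, every volume preserving $C^{1+\alpha}$ DA diffeomorphism is ergodic \cite[Corollary 1.2]{GS}. So $f^2$ is ergodic in all cases. By Pesin's formula the entropy of volume is $h=\lambda^u_f+\max\{\lambda^c_f,0\}$.

If $h\le\lambda^u_A$, then $\lambda^u_f+\lambda^c_f\le\lambda^u_A$, and item i) of Theorem \ref{t.ergodic} gives case i). If $h>\lambda^u_A$, item ii) gives $\lambda^c_f\ge h-\lambda^u_A>0$. Hence $h=\lambda^u_f+\lambda^c_f$ and $\lambda^u_f\le\lambda^u_A$, and the dimension is $1-(\lambda^u_A-\lambda^u_f)/\lambda^c_f$. This is case ii) if $\lambda^u_f<\lambda^u_A$, and case iii) otherwise. Theorem \ref{t.main} is proved.

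For the corollary we use a theorem of Bochi, Katok and Rodriguez Hertz \cite[Theorem 1.7]{BKR}. It says that whenever
$$0<\lambda^c<\lambda^u\le\lambda^u_A\quad\text{and}\quad\lambda^u+\lambda^c\le\lambda^u_A+\lambda^c_A,$$
there is a volume preserving $C^\infty$ Anosov diffeomorphism homotopic to $A$, with a dominated splitting into three line bundles, whose positive exponents are $\lambda^c$ and $\lambda^u$. The choice $(\lambda^c,\lambda^u)=(\lambda^u_A/4,\lambda^u_A/2)$ gives a strict inequality in case i). This persists under $C^1$ perturbation, because the exponents are integrals of functions that vary continuously with $f$. The choice $\lambda^c=\lambda^c_A/2$, $\lambda^u=\lambda^u_A-(1-s)\lambda^c$ gives dimension $s$. \hfill$\Box$

\medskip
\textit{Remark.} Theorem \ref{t.main} fails for reducible linearizations. Take $A_1$ on $\T^3$ as in Corollary \ref{c.examples}, and $A_2$ hyperbolic on $\T^2$ with positive exponent larger than $\lambda^c_{A_1}$. Let $f=A_1\times f_2$, where $f_2$ is a small area preserving perturbation of $A_2$ with smaller positive exponent. The center foliation of $f$ is linear, although $\lambda^u_f<\lambda^u_{A_1\times A_2}$.

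\section{Entropy of sums}\label{s.inverse}

We return to the notation of \S\ref{ss.coding}. From now on, constants implicit in $O(\cdot)$ depend only on $A$.

\subsection{Noisy observations}

Fix a grid of unit cubes in $E$, and let $[u]$ be the cube containing $u$. For a random vector $U$ put $S(U)=H([U])$ and $S(U\mid\cG)=H([U]\mid\cG)$. We use the same notation for probability measures on $E$.

An integer vector whose norm has bounded mean has bounded entropy. Therefore $H([U']\mid[U])=O(1)$ whenever $\Ex|U'-LU|=O(1)$ for some affine map $L$ with Lipschitz constant $O(1)$. In particular $S$ changes by $O(1)$ under isometries, under $D$, under a change of grid, and under perturbations of bounded mean. Also $S(D^sU)\le S(D^tU)+O(1)$ for $s\le t$. We use these facts freely, for conditional laws as well.

Fix $P\in\cP$, $P\ne0$. Let $G_0,G_1,\dots$ be independent random vectors in $P$ with density proportional to $e^{-|g|}$, independent of all other data. For a finitely valued random vector $U$ in $P$, the \emph{observation of $U$ up to scale $t$} is
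$$O^U_t=(D^sU+G_s)_{0\le s\le t}.$$
Bayes' formula defines conditional laws given $O^U_t=o$ for every $o$. The log-likelihood of $o$ given $U=u$ is $-\sum_s|o_s-D^su|$, up to a constant. Replacing $u$ by $u+w$, or $o$ by $o+(D^sw)_s$, changes it by at most
\begin{equation}\label{e.lip}
\sum_{s\le t}|D^sw|=O(|D^tw|).
\end{equation}

\begin{lemma}\label{l.obs}
Let $\cG$ be a $\sigma$-algebra such that $(U,\cG)$ is independent of the $G_s$. Then, for $t,m\ge0$,
\begin{align}
I(U;O^U_t\mid\cG)&=S(D^tU\mid\cG)+O(1),\label{e.obs1}\\
S(D^{t+m}U\mid O^U_t)&=S(D^{t+m}U)-S(D^tU)+O(1).\label{e.obs2}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{e.lip}, once $[D^tU]$ is known, the possible laws of $O^U_t$ have densities with bounded ratios. So $I(U;O^U_t\mid[D^tU],\cG)=O(1)$. Also $H([D^tU]\mid O^U_t)=O(1)$, since $\Ex|G_t|=O(1)$. The chain rule gives \eqref{e.obs1}. Applying \eqref{e.obs1} with $\cG$ trivial and with $\cG=\sigma([D^{t+m}U])$, we get $I([D^{t+m}U];O^U_t)=S(D^tU)+O(1)$. This is \eqref{e.obs2}.
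\end{proof}

\subsection{An inverse theorem}

Suppose that $Y$ has substantial entropy at small scales, but that neither $W$ nor the fine structure of $W+Y$ reveals much about $Y$. We show that $W$ then fills an eigendirection at a definite proportion of scales. Write $P\ominus\ell$ for the orthogonal complement of $\ell$ in $P$.

\begin{prop}\label{p.inverse}
For every $c>0$ there is $p>0$ with the following property. Consider a sequence of data $(P,W,Y,T)$, where $T\to\infty$ and $W,Y$ are finitely valued random vectors in $P\in\cP$. Put $Z=W+Y$ and assume
\begin{equation}\label{e.hyp}
I(Y;W)=o(T),\qquad I(Y;O^Z_T\mid O^Z_0)=o(T),\qquad S(D^TY)-S(Y)\ge cT.
\end{equation}
Fix $m\ge2$. Choose $t$ uniformly in $\{0,\dots,T-m\}$, and let $\tau$ be the conditional law of $D^{t+m}W$ given $(t,O^W_t)$. Then for all large $T$, with probability at least $p$, there is a line $\ell\subset P$, $\ell\in\cP$, such that
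\begin{equation}\label{e.sat}
S(\tau)\ge S(\pi_{P\ominus\ell}\tau)+m\chi(\ell)-O(\log m).
\end{equation}
\end{prop}

\begin{proof}
Write $\|\cdot\|$ for total variation distance, and $\beta+z$ for the translate of a measure $\beta$ by $z$. Let $e^{\bar\chi}$ be the largest eigenvalue of $D$.

\medskip
\textit{Step 1: almost invariance under translations.}
For $U=W,Z$, let $\beta^U_t(o)$ be the law of $D^{t+m}U+G_{t+m}$ given $O^U_t=o$. For a value $y$ of $Y$ put $\mathbf y=(D^sy)_{s\le t}$ and
$$e_t(o,y)=\big\|\beta^W_t(o)+D^{t+m}y-\beta^Z_t(o+\mathbf y)\big\|.$$
By the chain rule and \eqref{e.hyp}, for $U=W,Z$,
$$\sum_{t=0}^{T-m}I(Y;O^U_{t+m}\mid O^U_t)\le m\,I(Y;O^U_T\mid O^U_0)=o(T).$$
By Pinsker's inequality, conditioning further on $Y$ changes $\beta^W_t(O^W_t)$ and $\beta^Z_t(O^Z_t)$ by $o(1)$ in total variation, on average over $t$ and the outcome. Given $Y=y$ we have $O^Z_t=O^W_t+\mathbf y$, and the two conditioned laws differ exactly by the translation $D^{t+m}y$. Hence
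\begin{equation}\label{e.pinsker}
\sum_{t=0}^{T-m}\Ex\,e_t(O^W_t,Y)=o(T).
\end{equation}
Let $y,y'$ be two values of $Y$ and $v=D^t(y-y')$. By \eqref{e.lip} and Bayes' formula, $\|\beta^Z_t(o+\mathbf y)-\beta^Z_t(o+\mathbf y')\|=O(|v|)$. So $\beta=\beta^W_t(o)$ satisfies
\begin{equation}\label{e.transl}
\|(\beta+D^mv)-\beta\|\le e_t(o,y)+e_t(o,y')+O(|v|).
\end{equation}

\textit{Step 2: values of $Y$ at a prescribed distance.}
Put $\phi(u)=S(D^uY\mid O^W_T)$. Then $\phi(T)-\phi(0)\ge cT-o(T)$ by \eqref{e.hyp}, and $|\phi(u+1)-\phi(u)|=O(1)$. For fixed $r\ge1$, telescoping gives
$$\sum_{u=0}^{T-1}H\big([D^{u+r}Y]\bigm|[D^uY],O^W_T\big)\ge\sum_{u=0}^{T-1}\big(\phi(u+r)-\phi(u)\big)\ge rcT-o(T).$$
Let $Y_u$ be a conditionally independent copy of $Y$ given $([D^uY],O^W_T)$. Then $(O^W_T,Y_u)$ has the same law as $(O^W_T,Y)$, and $|D^u(Y-Y_u)|\le\sqrt d$. Let $p_u$ be the probability that $|D^{u+r}(Y-Y_u)|\ge1$.

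The $u$-th term on the left does not change if we also condition on $Y_u$. Distinguishing whether the last event occurs, we see that this term is at most $O(1)+p_uO(r)$. So we can fix $r$ and $p>0$, depending only on $c$ and $A$, such that $\frac1T\sum_{u<T}p_u\ge4p$ for large $T$. In particular, for $u$ uniform in $\{0,\dots,T-1\}$, with probability at least $4p$ we have
\begin{equation}\label{e.annulus}
e^{-r\bar\chi}\le|D^u(Y-Y_u)|\le\sqrt d.
\end{equation}

\textit{Step 3: alignment with an eigenspace.}
Put $\eta=e^{-m\bar\chi}/m$. Call $v\ne0$ \emph{aligned} if $|v|\le\eta$ and the component $v_*$ of $v$ in some eigenspace of $D$ satisfies $|v-v_*|\le\eta|v|$.

Let $0<|w|\le\sqrt d$. The ratio of the norms of two nonzero components of $D^{-s}w$ is a geometric sequence in $s$. So it lies in $[\eta/d,d/\eta]$ for only $O(\log(1/\eta))$ integers $s$. Likewise $|D^{-s}w|>\eta$ for only $O(\log(1/\eta))$ integers $s\ge1$. Hence there is $M=M(m,A)$ such that $D^{-s}w$ is aligned for at least half of the integers $s\in\{1,\dots,M\}$.

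Choose $s$ uniformly in this range, independently of everything else, and put $t=u-s$. Each value of $t$ has probability at most $1/T$, and $0\le t\le T-m$ with probability $1-o(1)$. By \eqref{e.annulus}, with probability at least $2p$ the vector $v=D^t(Y-Y_u)$ is aligned and $|v|\ge e^{-(r+M)\bar\chi}$. By \eqref{e.pinsker}, both $e_t(O^W_t,Y)$ and $e_t(O^W_t,Y_u)$ tend to $0$ in probability. So \eqref{e.transl} shows that, for large $T$ and with probability at least $p$, the measure $\beta=\beta^W_t(O^W_t)$ satisfies
\begin{equation}\label{e.inv}
\|(\beta+D^mv)-\beta\|=O(|v|)\quad\text{for some aligned }v\in P.
\end{equation}
This is a property of $(t,O^W_t)$ alone. It therefore also has probability at least $p$ when $t$ is uniform in $\{0,\dots,T-m\}$.

\medskip
\textit{Step 4: \eqref{e.inv} implies \eqref{e.sat}.}
Put $\ell=\mathbb Rv_*$, $P'=P\ominus\ell$, $z=D^mv$ and $L=\lceil1/(m|v|)\rceil$. Then
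$$\tfrac12e^{m\chi(\ell)}|v|\le|\pi_\ell z|\le1,\qquad|\pi_{P'}z|\le|v|,$$
and $\|(\beta+iz)-\beta\|=O(1/m)$ for $0\le i<L$.

Use a grid of unit cubes adapted to $P=\ell\oplus P'$. A \emph{column} is the union of the cubes with a given projection to $P'$. Put $N=e^{m\chi(\ell)}/m^2$, and let $B$ be the union of the cubes that carry more than $1/N$ of the $\beta$-mass of their column. Each column contains at most $N$ such cubes.

Any progression $\{x+iz:0\le i<L\}$ meets $O(1)$ columns. It has at most $2/|\pi_\ell z|\le4mLe^{-m\chi(\ell)}$ points in each cube. So it has $O(L/m)$ points in $B$, and
$$\beta(B)\le\frac1L\sum_{i<L}\beta(B-iz)+O(1/m)=O(1/m).$$
Outside $B$, the conditional probability of a cube given its column is at most $1/N$. Hence
$$S(\beta)-S(\pi_{P'}\beta)\ge(1-\beta(B))\log N-O(1)\ge m\chi(\ell)-O(\log m).$$
Finally, $\beta$ is the convolution of $\tau$ with the law of $G_{t+m}$. Replacing $\beta$ by $\tau$ changes each entropy by $O(1)$.
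\end{proof}

\section{Linear automorphisms}\label{s.linear}

The goal of this section is Theorem \ref{t.linear}. We first show that distinct digit words have well separated projections. We then bound from below the entropy of these projections.

\subsection{Separation of words}

Let $\cW_n$ be the set of words $a_1^n$ that occur as digits of points of $\T^d$. Subwords of such words occur as well. For $a\in\cW_n$ put
$$X(a)=\sum_{k=1}^nA^{-k}a_k^+\in E,\qquad\Gamma(a)=\sum_{k=1}^nA^{n-k}a_k\in\Z^d.$$
Then $|X(a)|=O(1)$, $|\Gamma(a)|\le e^{O(n)}$ and $D^nX(a)=R^{-n}\Gamma(a)^+$. If $a$ is the word of $x$, then $\Gamma(a)=A^nx_0-x_n$.

\begin{lemma}\label{l.mult}
Each fiber of $\Gamma:\cW_n\to\Z^d$ has $O(n^d)$ elements.
\end{lemma}

\begin{proof}
Suppose the words of $x$ and $x'$ lie in the same fiber. Then $A^k(x_0-x_0')$ is bounded for $k=0$ and $k=n$, and hence, by hyperbolicity, for all $0\le k\le n$. The word of $x'$ is determined by the integer translates of $Q$ that contain $A^kx_0'$, $1\le k\le n$. It is therefore determined by the position of $x_0'$ relative to $O(n)$ affine hyperplanes that depend only on $x$. There are $O(n^d)$ possible positions.
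\end{proof}

Let $K$ be the closure of $\{R^n:n\in\Z\}$. It is a compact abelian group commuting with $D$. The next lemma is a Liouville estimate, averaged over $K$.

\begin{lemma}\label{l.sep}
There is an integer $q\ge2$ with the following property. Call $P\in\cP$ \emph{$k$-separating} if
$$|D^{qk}\pi_P(X(a)-X(a'))|>\sqrt d\quad\text{for all }a,a'\in\cW_k\text{ with }\Gamma(a)\ne\Gamma(a').$$
Then for every $k\ge1$ and $P\ne0$, the set of $g\in K$ for which $gP$ is $k$-separating has Haar measure at least $3/4$.
\end{lemma}

\begin{proof}
Choose left eigenvectors of $A$ with algebraic integer entries, Galois conjugate to one another. By irreducibility, the product of their values at $\gamma\in\Z^d\setminus\{0\}$ is a nonzero integer. So every coordinate of $\gamma$ in a complex eigenbasis has modulus at least $c_1|\gamma|^{1-d}$. Here the $c_i>0$ depend only on $A$.

Let $w\in P$ be a unit eigenvector of $D$. Expanding in an orthonormal complex eigenbasis of $A|_E$,
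$$\langle gw,\gamma^+\rangle=\sum_ib_i\psi_i(g),\qquad\max_i|b_i|\ge c_2|\gamma|^{1-d}.$$
The sum runs over the eigenvalues of $A$ of one given modulus, and $\psi_i$ is the character by which $K$ acts on the $i$-th eigenline. By total irreducibility, no ratio of two distinct eigenvalues is a root of unity. So the $\psi_i$ are distinct on the identity component of $K$, which is a torus. We can therefore fix a homomorphism $S^1\to K$ along which they become distinct powers $z^{n_i}$.

On each coset of its image, our function is a trigonometric polynomial in one variable, of bounded degree, with coefficients of moduli $|b_i|$. Factoring it into linear terms shows that its modulus is at most $\epsilon\max|b_i|$ on a set of measure $O(\epsilon^{c_3})$. By Fubini's theorem,
$$\operatorname{Haar}\{g:|\langle gw,\gamma^+\rangle|\le\epsilon|\gamma|^{1-d}\}=O(\epsilon^{c_3}).$$

For $\gamma=\Gamma(a)-\Gamma(a')$ we have
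$$|D^{qk}\pi_{gP}(X(a)-X(a'))|\ge e^{c_4(q-1)k}\,|\langle R^kgw,\gamma^+\rangle|.$$
There are $e^{O(k)}$ such vectors $\gamma$, each of norm at most $e^{O(k)}$. A union bound finishes the proof if $q$ is large.
\end{proof}

\subsection{Typical laws on words}

Fix a metric for the weak$^*$ topology on probability measures on digit sequences. Let $\mathsf d(a)$ be the distance from $\hat\nu$ to the invariant measure on the periodic orbit $\cdots aaa\cdots$. The \emph{defect} of a probability $\theta$ on $\cW_n$ is
$$\Delta(\theta)=\frac1n+\int\mathsf d\,d\theta+\Big|\frac{H(\theta)}n-h\Big|.$$
For a random word $a$, we write $\Delta(a)$ for the defect of its law, and $\Delta(a\mid\cG)$ for the random defect of its conditional law. Small defect passes to subwords and survives mild conditioning.

\begin{lemma}\label{l.typ}
Consider a sequence of random words $a\in\cW_n$ with $n\to\infty$.
\begin{itemize}
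\item[i)] If $\Ex\,\mathsf d(a)\to0$, then $H(a)\le nh+o(n)$. If also $H(a\mid\cG)\ge nh-o(n)$, then $\Ex\,\Delta(a\mid\cG)\to0$.
\item[ii)] Suppose $\Delta(a)\to0$ and $n=qk$. Put $a'=a_1^k$ and $a''=a_{k+1}^n$. Then $I(a';a'')=o(n)$, and $\Delta(a')$, $\Delta(a'')$ and $\Ex\,\Delta(a''\mid a')$ tend to $0$.
\item[iii)] Suppose $\Delta(a)\to0$. Let $\cG_t\supset\sigma(a_1^t)$ be $\sigma$-algebras with $I(a;\cG_t\mid a_1^t)=O(1)$. Choose $t$ uniformly in $\{0,\dots,n-m\}$, and let $\vartheta$ be the conditional law of $a_{t+1}^{t+m}$ given $t$ and $\cG_t$. Then $\lim_{m\to\infty}\limsup_n\Ex\,\Delta(\vartheta)=0$.
\end{itemize}
\end{lemma}

\begin{proof}
i) Cut $a$ into blocks of a fixed length $r$, and average over the $r$ ways of doing so. By concavity, $H(a)\le\frac nrH(\bar\theta_r)+O(r)$, where $\bar\theta_r$ is the mean law of a block. This law converges to the $r$-digit marginal of $\hat\nu$. Letting $r\to\infty$ gives the first claim.

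Since the sequence was arbitrary, the positive part of $H(\theta)/n-h$ is uniformly small when $1/n+\int\mathsf d\,d\theta$ is small. Apply this to the conditional laws $\theta$ of $a$. The positive part of $H(\theta)/n-h$ then tends to $0$ in mean, while its mean is at least $-o(1)$. This gives the second claim.

ii) The empirical measure of $a$ is, up to $o(1)$, the convex combination of those of $a'$ and $a''$ with weights $1/q$ and $1-1/q$. As $\hat\nu$ is an extreme point of the invariant measures, $\Ex\,\mathsf d(a')$ and $\Ex\,\mathsf d(a'')$ tend to $0$. By i), $H(a')\le kh+o(n)$ and $H(a'')\le(n-k)h+o(n)$. Since $H(a',a'')=nh+o(n)$, both are equalities and $I(a';a'')=o(n)$. Now apply i).

iii) For fixed $m$, the law of $a_{t+1}^{t+m}$, with $t$ random, converges to the $m$-digit marginal of $\hat\nu$. The integral of $\mathsf d$ for this marginal tends to $0$ as $m\to\infty$, by Birkhoff's theorem. The chain rule gives
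$$\Ex H(\vartheta)\ge\frac{mH(a)-O(m^2)}{n-m+1}-O(1)=mh-O(1)+o(1).$$
The conclusion follows from i) by a diagonal argument.
\end{proof}

\subsection{Entropy of projections}

For $a$ with law $\theta$ on $\cW_n$, and $P\in\cP$, put
$$F(\theta,P)=\frac1nS(D^n\pi_PX(a)).$$
This quantity is bounded. For each value $\kappa$ of $\chi$, consider the worst case
$$\delta(\kappa)=\lim_{x\downarrow0}\ \inf\{F(\theta,P):\ \Delta(\theta)\le x,\ \chi(P)=\kappa\}.$$
The infimum is over words of all lengths. The set is nonempty, since the marginals of $\hat\nu$ have defect tending to $0$. By definition there is a bounded nondecreasing function $\varepsilon(x)\ge0$, tending to $0$ with $x$, such that
\begin{equation}\label{e.worst}
F(\theta,P)\ge\delta(\chi(P))-\varepsilon(\Delta(\theta))\quad\text{for all }\theta\text{ and }P.
\end{equation}

We shall use two consequences of self-similarity. Let $t+m\le n$ and $\cG\supset\sigma(a_1^t)$, and let $\vartheta$ be the conditional law of $a_{t+1}^{t+m}$ given $\cG$. We have
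$$D^{t+m}\pi_PX(a)=D^{t+m}\pi_PX(a_1^t)+R^{-t}D^m\pi_{R^tP}X(a_{t+1}^{t+m})+O(1).$$
Therefore, for each outcome of $\cG$,
\begin{equation}\label{e.self}
S\big(\operatorname{Law}(D^{t+m}\pi_PX(a)\mid\cG)\big)=mF(\vartheta,R^tP)+O(1).
\end{equation}
Next, the cube $[D^t\pi_PX(a)]$ is determined, up to $O(1)$ choices, both by $a_1^t$ and by $[D^{t+m}\pi_PX(a)]$. The chain rule gives
\begin{equation}\label{e.super}
S(D^{t+m}\pi_PX(a))\ge S(D^t\pi_PX(a))+S(D^{t+m}\pi_PX(a)\mid a_1^t)-O(1).
\end{equation}

\begin{prop}\label{p.proj}
For every value $\kappa$ of $\chi$ we have $\delta(\kappa)\ge\min\{h,\kappa\}$.
\end{prop}

\begin{proof}
We argue by induction on the finitely many values $\kappa$. The case $\kappa=0$ is trivial. Assume the result for all smaller values, and suppose that $\delta:=\delta(\kappa)<\min\{h,\kappa\}$. Call a sequence $(\theta,P)$ with $\chi(P)=\kappa$ \emph{minimizing} if $\Delta(\theta)\to0$ and $F(\theta,P)\to\delta$.

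\medskip
\textit{Step 1: there is a minimizing sequence with $\theta$ on $\cW_{qk}$ and $P$ $k$-separating.}
Start from any minimizing sequence, and let $a\in\cW_n$ have law $\theta$. Passing to a subsequence, we may assume that the subspaces $P$ converge. Fix $k$ and put $m=qk$. Choose $t$ uniformly in $\{0,\dots,n-m\}$, and let $\vartheta$ be the conditional law of $a_{t+1}^{t+m}$ given $(t,a_1^t)$. Summing \eqref{e.super} over $t$ and using \eqref{e.self}, we get
$$\limsup_n\Ex F(\vartheta,R^tP)\le\delta+O(1/m).$$
Together with \eqref{e.worst} and Lemma \ref{l.typ} iii), this gives
$$\lim_{k\to\infty}\limsup_n\Ex\big(\Delta(\vartheta)+|F(\vartheta,R^tP)-\delta|\big)=0.$$
As $n\to\infty$, the element $R^t$ equidistributes in $K$. Being $k$-separating is an open condition. So by Lemma \ref{l.sep}, $R^tP$ is $k$-separating with probability at least $3/4-o(1)$. By Markov's inequality we can select, for each $k$, an outcome $(\vartheta,R^tP)$ so as to form the required sequence.

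\medskip
\textit{Step 2: Proposition \ref{p.inverse} applies.}
Take the sequence from Step 1, and let $a$ have law $\theta$. Put $n=qk$ and $T=n-k$, and split $a=(a',a'')$ as in Lemma \ref{l.typ} ii). Define
$$Z=D^k\pi_PX(a),\qquad Y=D^k\pi_PX(a'),\qquad W=Z-Y=R^{-k}\pi_{R^kP}X(a'').$$
Note that $|W|=O(1)$. By \eqref{e.super},
$$n\delta+o(n)=S(D^TZ)\ge S(Y)+S(D^TW\mid a')-O(1).$$
By \eqref{e.worst} and Lemma \ref{l.typ} ii), the two terms on the right are at least $k\delta-o(n)$ and $T\delta-o(n)$. Hence
\begin{equation}\label{e.equal}
S(Z)=S(Y)+O(1)=k\delta+o(n),\qquad S(D^TW\mid a')=T\delta+o(n).
\end{equation}

We check the three conditions in \eqref{e.hyp}. First, $I(Y;W)\le I(a';a'')=o(n)$.

Second, $O^Z_t$ depends on $a$ only through $Z$, so \eqref{e.obs1} gives
$$I(a';O^Z_t)=I(Z;O^Z_t)-I(Z;O^Z_t\mid a')=S(D^tZ)-S(D^tW\mid a')+O(1).$$
By \eqref{e.equal}, this equals $k\delta+o(n)$ both for $t=0$ and for $t=T$. Therefore $I(Y;O^Z_T\mid O^Z_0)\le I(a';O^Z_T\mid O^Z_0)=o(n)$.

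Third, $P$ is $k$-separating, so $[D^TY]$ determines $\Gamma(a')$. By Lemma \ref{l.mult},
$$S(D^TY)\ge H(a')-O(\log k)=kh-o(n).$$
So $S(D^TY)-S(Y)\ge cT$ for large $k$, with $c=(h-\delta)/q>0$.

\medskip
\textit{Step 3: the contradiction.}
Fix $m$, and let $p$, $t$ and $\tau$ be as in Proposition \ref{p.inverse}. We have $S(D^TW)\le S(D^TW\mid a')+I(a';a'')=T\delta+o(n)$. Summing \eqref{e.obs2} over $t$ therefore gives
\begin{equation}\label{e.upper}
\frac1m\,\Ex S(\tau)\le\delta+O(1/m)+o(1).
\end{equation}

For a lower bound, let $\cG_t$ be generated by $O^W_t$ and the first $t$ digits of $a''$. These digits determine $D^tW$ up to $O(1)$. So by \eqref{e.obs1}, the word $a''$ and the $\sigma$-algebras $\cG_t$ satisfy the hypotheses of Lemma \ref{l.typ} iii). Let $\vartheta$ be the conditional law defined there, and put
$$\mathcal E=\Ex\big[\varepsilon(\Delta(\vartheta))\bigm|t,O^W_t\big].$$
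Then $\lim_m\limsup_k\Ex\,\mathcal E=0$.

The measure $\tau$ is an average of conditional laws given $\cG_t$. By concavity of entropy, \eqref{e.self} and \eqref{e.worst},
\begin{equation}\label{e.lower}
\frac1mS(\pi_{P'}\tau)\ge\delta(\chi(P'))-\mathcal E-O(1/m)\quad\text{for all }P'\subset P,\ P'\in\cP.
\end{equation}
For each outcome $(t,O^W_t)$ this holds for all $P'$ at once. So $P'$ may be chosen depending on the outcome.

Taking $P'=P$ gives $S(\tau)/m\ge\delta-\mathcal E-O(1/m)$ for every outcome. With probability at least $p$ we also have \eqref{e.sat}, and then we take $P'=P\ominus\ell$. By the induction hypothesis,
$$\delta(\chi(P'))+\chi(\ell)\ge\min\{h,\kappa-\chi(\ell)\}+\chi(\ell)\ge\min\{h,\kappa\}.$$
So on this event $S(\tau)/m\ge\min\{h,\kappa\}-\mathcal E-O(m^{-1}\log m)$.

Take expectations and compare with \eqref{e.upper}. Let $k\to\infty$ and then $m\to\infty$. Since $p$ does not depend on $m$, we obtain
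$$\delta\ge(1-p)\delta+p\min\{h,\kappa\}>\delta,$$
a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{t.linear}}

Put $P=V^\perp$, $U=\pi_Px_0^+$ and $h^\perp=h-h_\nu(A,V)$. We must show that $h^\perp=\min\{h,\chi(P)\}$. Since $H(a_1^n\mid\cA)=nh$, formula \eqref{e.smb} gives
\begin{equation}\label{e.mutual}
nh^\perp=I(a_1^n;U\mid\cA).
\end{equation}

\textit{Lower bound.} Let $\vartheta$ be the conditional law of $a_1^n$ given $\cA$. By Birkhoff's theorem and Lemma \ref{l.typ} i), $\Ex\,\Delta(\vartheta)\to0$. Moreover $D^nU=D^n\pi_PX(a_1^n)+O(1)$. By \eqref{e.mutual}, \eqref{e.worst} and Proposition \ref{p.proj},
$$nh^\perp\ge I(a_1^n;[D^nU]\mid\cA)=n\,\Ex F(\vartheta,P)+O(1)\ge n\min\{h,\chi(P)\}-o(n).$$

\textit{Upper bound.} Clearly $h^\perp\le h$. Put $s_N=S(D^NU\mid\cA)$. Since $U$ is bounded, $s_N\le N\chi(P)+O(1)$. Given $a_1^n$, the vector $D^NU$ is a translate of $R^{-n}D^{N-n}\pi_Px_n^+$. By stationarity,
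$$s_N-s_{N-n}=I(a_1^n;[D^NU]\mid\cA)+O(1).$$
Fix $n$ and let $N\to\infty$. The partitions of the range of $U$ defined by $[D^NU]$ have diameters tending to $0$, so the mutual information converges to \eqref{e.mutual}. Thus $s_N-s_{N-n}\ge nh^\perp-O(1)$ for all large $N$. Summing along an arithmetic progression of step $n$ gives $n\chi(P)\ge nh^\perp-O(1)$. Letting $n\to\infty$, we conclude that $h^\perp\le\chi(P)$. \hfill$\Box$

\end{document}
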